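\documentclass[11pt,leqno]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
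\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{A sharp distortion threshold for almost equilateral sets in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subset of a normed space is \emph{$D$-equilateral} if its nonzero distances are within a factor $D$ of one another. For $D>\sqrt2$, every $n$-dimensional normed space is known to contain a $D$-equilateral set of size exponential in $n$, and a long-standing problem asks whether this holds for all $D>1$. We show that it does not, and that $\sqrt2$ is the exact threshold. In the space of $r^2\times r$ matrices with the operator norm, which has dimension $n=r^3$, a $D$-equilateral set has at most $\exp(C(D)\,n^{2/3}\log n)$ points if $D<\sqrt2$, and at most $\exp(o(n))$ points if $D=\sqrt2$. Conversely, for every $D>1$, every $n$-dimensional normed space contains a $D$-equilateral set with at least $\exp(c(D)\sqrt n/\log n)$ points. The proofs use Gaussian regularization of random sums and small-ball estimates that are valid in every norm.
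\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $X$ be a normed space and let $D\ge1$. A set $A\subseteq X$ is \emph{$D$-equilateral} if there is $a>0$ such that
\[ a\le \|x-y\|_X\le Da \qquad\text{for all distinct } x,y\in A. \]
We write $e_D(X)$ for the largest cardinality of such a set. Thus $e_D(X)\ge N$ exactly when the complete graph on $N$ vertices, with its graph metric, embeds into $X$ with distortion at most $D$. If $\dim(X)=n\ge 1$, then comparing volumes gives
\begin{equation}\label{eq:trivial}
\max\big\{2,(D/2)^n\big\}\le e_D(X)\le (2D+1)^n.
\end{equation}

So $e_D(X)$ is exponential in the dimension, uniformly over all norms, as soon as $D>2$. Bourgain extended this to all $D>\sqrt2$ using the quotient of subspace theorem (see \cite[Theorem 4.3]{FL94}). Arias-de-Reyna, Ball and Villa \cite{ABV98} then showed that independent uniform points of the unit ball already have the required property. For $D$ close to $1$, exponential lower bounds are known in special cases. Bastero, Bernu\'es and Kalton \cite{BBK89} proved one in 1989 for spaces with a $1$-subsymmetric basis. Others hold for uniformly convex spaces, with a rate depending on the modulus of convexity \cite{ABV98}, and for further families including Schatten classes \cite{BB91,BPS95}.

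The question behind these results is whether for every $\varepsilon>0$ there is $c(\varepsilon)>0$ such that
\begin{equation}\label{eq:question}
e_{1+\varepsilon}(X)\ge \exp\big(c(\varepsilon)\,n\big)\qquad\text{for every $n$-dimensional normed space } X.
\end{equation}
Ostrovskii and Randrianantoanina \cite[Section 2.2]{OR16} record it as a long-standing open problem. For $1<D<\sqrt2$, the best general estimate we are aware of is $\log e_D(X)\ge c(D)\exp\big(c(D)\sqrt{\log n}\big)$, which follows from the theorem of Alon and Milman \cite{AM83} on subspaces close to $\ell_2^k$ or $\ell_\infty^k$.

Recently, Altschuler, Dodos, Tikhomirov and Tyros \cite{ADTT25} found the dimension at which bounded degree trees embed geometrically into every normed space. They map vertices to sums of independent random vectors from the unit ball, regularize these sums by a Gaussian term, and control them by small-ball estimates that do not depend on the norm. Random sums and small-ball estimates also appear, in a different form, in our study of the question above. The answer is negative, and the range $D>\sqrt2$ cannot be enlarged at all.

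\begin{theorem}[Distortion threshold for almost equilateral sets]\label{thm:main}
For $1<D<\sqrt2$ there are positive constants $\alpha_0(D)$ and $\alpha_1(D)$, and there is an absolute constant $\alpha_2$, such that the following hold for every integer $n\ge2$.
\begin{enumerate}
\item[$(A)$] There is an $n$-dimensional normed space $X_n$ such that
\[ \log e_D(X_n)\le \alpha_1(D)\, n^{2/3}\log n \ \ \text{ for all } 1<D<\sqrt2,
\qquad \log e_{\sqrt2}(X_n)\le \alpha_2\, n^{23/24}\log n. \]
\item[$(B)$] Every $n$-dimensional normed space $X$ satisfies
\[ \log e_D(X)\ge \alpha_0(D)\,\frac{\sqrt n}{\log n} \ \ \text{ for all } 1<D<\sqrt2. \]
\end{enumerate}
\end{theorem}

In particular, \eqref{eq:question} holds for some $c(\varepsilon)>0$ if and only if $1+\varepsilon>\sqrt2$.

\begin{remark}
The space $X_n$ is explicit. It is any $n$-dimensional subspace of the $r^2\times r$ matrices with the operator norm, where $r=\lceil n^{1/3}\rceil$. When $n=r^3$ this space contains $\ell_2^{r^2}$ isometrically, so for this example the first bound in part $(A)$ is optimal up to the logarithm.
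\end{remark}

The theorem can be read as a statement about the dimension needed for an embedding. Let $m_D(N)$ be the least $m$ such that the $N$-point equilateral metric space embeds with distortion at most $D$ into every $m$-dimensional normed space. For $D>\sqrt2$ this quantity has order $\log N$. Solving the inequalities of Theorem~\ref{thm:main} for $n$ shows that below $\sqrt2$ it jumps to a higher power of $\log N$, but stays polylogarithmic.

\begin{corollary}
For $1<D<\sqrt2$ there are $c(D),C(D)>0$ such that, for all large $N$,
\[ c(D)\Big(\frac{\log N}{\log\log N}\Big)^{3/2}\le m_D(N)\le C(D)\,\big(\log N\cdot\log\log N\big)^2. \]
\end{corollary}

\begin{remark}
Part $(A)$ also shows that no probability measure on $X_n$ has exponentially concentrated distances. If $\bY,\bY'$ are i.i.d.\ random vectors in $X_n$, $a>0$ and $1<D<\sqrt2$, then
\[ \PP\big(\|\bY-\bY'\|_{X_n}\notin[a,Da]\big)\ge e_D(X_n)^{-2}\ge \exp\big(-2\alpha_1(D)\,n^{2/3}\log n\big). \]
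Otherwise, $e_D(X_n)+1$ independent copies of $\bY$ would be $D$-equilateral with positive probability.
\end{remark}

Our bounds locate the threshold, but they do not determine the growth below it. We leave two questions open.

\begin{problem}[The exponent]
Fix $1<D<\sqrt2$. Is the minimum of $\log e_D(X)$ over all $n$-dimensional normed spaces equal to $n^{2/3+o(1)}$?
\end{problem}

\begin{problem}[Unconditional norms]
Does \eqref{eq:question} hold for all spaces with a $1$-unconditional basis?
\end{problem}

\subsection*{Proof overview}

Part $(A)$ compares two quantities: the radius of a ball needed to hold a set of diameter $2$, and the separation that many points can have inside a ball of radius $1$. In Hilbert space both are about $\sqrt2$, and in $\ell_\infty$ they are $1$ and $2$. In both cases the product is $2$, which leaves room for large almost equilateral sets. We show that, up to subexponential factors in cardinality, rectangular matrices have the smaller constant on both counts. A set of diameter $2$ has a large subset in a ball of radius about $1$ (Lemma~\ref{lem:jung}), and a large subset of such a ball has two points at distance at most about $\sqrt2$ (Lemma~\ref{lem:packing}).

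The first statement is the heart of the matter. Let $\bx$ be a random element of the set. We observe a few random sums of its columns,
\[ \bx\bu+\text{(small Gaussian vector)}, \]
with Gaussian coefficients $\bu$. Because of the regularization, each observation carries an amount of information proportional to the length of \emph{one} column. After a bounded number of observations, the conditional mean $\bz$ of $\bx$ is barely affected by one more. At that point we rotate $\bu$ continuously to $-\bu$, and find that $(\bx-\bz)\bu$ has an almost symmetric distribution. For a symmetric set the radius is half the diameter. This yields the desired radius in any weighted Hilbert--Schmidt norm (Lemma~\ref{lem:rotation}), and a multiplicative weights iteration transfers it to the operator norm.

For part $(B)$, suppose that $e_D(X)$ is small. Then sums of independent symmetric vectors from the unit ball have unusually \emph{large} small-ball probabilities (Lemma~\ref{lem:smallball}). Applied to a suitable distribution, this forces cancellation in random sums of functionals (Lemma~\ref{lem:cancel}). As a result, in isotropic position we can make a whole net of functionals small on a convex part of the unit ball of substantial volume. On this part the norm is close to a function with a small Euclidean Lipschitz constant. Independent Gaussian points conditioned to lie in it therefore have concentrated distances, and a small-ball estimate keeps these distances away from zero. Unlike in \cite{ADTT25}, the local lemma is not needed.

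Several classical devices enter along the way. The rotation of a Gaussian pair is that of Maurey and Pisier \cite{Pi86}. Conditioning on noisy observations at a small cost in entropy is familiar from stochastic localization; see \cite{El20,EM22}. The iteration in Lemma~\ref{lem:jung} is the matrix multiplicative weights method \cite{AK16}. The doubling in Lemma~\ref{lem:smallball} is in the spirit of Beck's work on $B$-convexity \cite{Be62}. Claim~\ref{cl:volume} combines Maurey's empirical method \cite{Pi81} with a passage to polar volumes, as in K\"onig and Milman \cite{KM87}.

\section{Background material}\label{sec2}

\subsection{Notation}

All spaces are real. The letters $C,c$ stand for positive absolute constants that may change from line to line; any dependence on parameters is displayed. For $X=(\R^n,\|\cdot\|_X)$ we denote by $B_X$ the closed unit ball, and by $\|\cdot\|_{X^*}$ the dual norm, whose unit ball is the polar body $B_X^\circ$. We write $\|\cdot\|_2$ for the Euclidean norm, $\vol$ for Lebesgue measure, and $|A|$ for the cardinality of a set $A$. Random vectors and matrices are set in boldface.

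The usual volume bound for nets gives the following.

\begin{fact}\label{fact:cells}
For $0<\kappa\le1$, the unit ball of an $m$-dimensional normed space can be partitioned into at most $(5/\kappa)^m$ sets of diameter at most $\kappa$.
\end{fact}

\subsection{Spaces of matrices}

Let $\M_{d,r}$ be the space of $d\times r$ matrices with the norm $\|x\|_\op:=\max\{\|xu\|_2\colon \|u\|_2=1\}$, and let $x^*$ denote the transpose of $x$. A \emph{density matrix} is a positive semidefinite $r\times r$ matrix $S$ with $\tr S=1$. It defines a Hilbertian seminorm on $\M_{d,r}$ by $\|x\|_S^2:=\tr(Sx^*x)$. If $\bu$ has the Gaussian law $N(0,S)$, then
\begin{equation}\label{eq:Snorm}
\E\|\bu\|_2^2=1 \qquad\text{and}\qquad \|x\|_S^2=\E\|x\bu\|_2^2\le\|x\|_\op^2.
\end{equation}
We also use the Golden--Thompson inequality: $\tr e^{H+H'}\le\tr(e^He^{H'})$ for symmetric matrices $H$ and $H'$ (see \cite[Section IX.3]{Bh97}).

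\subsection{Asymptotic geometric analysis}

The space $X=(\R^n,\|\cdot\|_X)$ is in \emph{isotropic position} if the uniform distribution on $B_X$ has identity covariance. A linear change of variables always achieves this. The next estimate is due to Bizeul and Klartag \cite[Section 1.2]{BK25}; Brazitikos and Pandis \cite{BP26} derive it from the slicing theorem. A classical substitute is described in Remark~\ref{rem:position}.

\begin{theorem}[Mean norm in isotropic position]\label{thm:M}
If $n\ge2$, $X=(\R^n,\|\cdot\|_X)$ is in isotropic position, and $\bG$ is a standard Gaussian vector in $\R^n$, then $\E\|\bG\|_X\le C\log n$.
\end{theorem}

The following statement combines the Blaschke--Santal\'o inequality with its reverse, due to Bourgain and Milman \cite{BM87}.

\begin{theorem}[Comparison of volume products]\label{thm:BM}
There is an absolute constant $0<c_0<1$ such that any two origin-symmetric convex bodies $K,L\subseteq\R^n$ satisfy
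\[ \vol(L)\vol(L^\circ)\ge c_0^n\vol(K)\vol(K^\circ). \]
\end{theorem}

\subsection{Gaussian estimates}

\begin{fact}\label{fact:gauss}
Let $\bG$ be a standard Gaussian vector in $\R^m$, and let $t,\delta>0$.
\begin{enumerate}
\item[(i)] If $T\subseteq\R^m$ is finite, nonempty and $\delta$-separated in the Euclidean norm, then $\log|T|\le C\delta^{-2}\big(\E\max_{f\in T}\langle f,\bG\rangle\big)^2$.
\item[(ii)] If $\bZ$ has the law of $\bG$ conditioned on a convex body, and $F\colon\R^m\to\R$ is $\delta$-Lipschitz, then $\PP\big(|F(\bZ)-\E F(\bZ)|>t\big)\le2\exp\big(-t^2/(2\delta^2)\big)$.
\item[(iii)] If $E=-E$ is a Borel set and $a\in\R^m$, then $\PP(\bG-a\in E)\ge e^{-\|a\|_2^2/2}\,\PP(\bG\in E)$.
\item[(iv)] If $m=dr$ and $\bG$ is viewed as a $d\times r$ matrix, then $\PP\big(\|\bG\|_\op>\sqrt d+\sqrt r+t\big)\le e^{-t^2/2}$.
\end{enumerate}
\end{fact}

Item (i) is Sudakov's inequality \cite[Chapter 5]{Pi89}. Item (ii) follows from Gaussian concentration and Caffarelli's contraction theorem \cite{Ca00}. For (iii), the left-hand side equals $e^{-\|a\|_2^2/2}\,\E[\cosh\langle a,\bG\rangle\,1_E(\bG)]$. Item (iv) is \cite[Theorem II.13]{DS01}.

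\subsection{Bounded differences and relative entropy}

Both of the next facts are standard; see \cite{BLM13}.

\begin{fact}\label{fact:mcdiarmid}
Let $F$ be a function of $w$ independent random variables that changes by at most $2$ when one variable is changed. Then $\PP(F\le\E F-t)\le\exp\big(-t^2/(2w)\big)$ for all $t>0$.
\end{fact}

\begin{fact}\label{fact:KL}
If $\mathsf P,\mathsf Q$ are probability measures with finite relative entropy $\mathrm{KL}(\mathsf P\|\mathsf Q)$, then every event $E$ with $\mathsf P(E)>0$ satisfies
\[ \mathsf P(E)\log\frac1{\mathsf Q(E)}\le \mathrm{KL}(\mathsf P\|\mathsf Q)+\log2. \]
\end{fact}

The second one is the data processing inequality for the indicator of $E$. Recall also that the relative entropy of $N(a,s^2I)$ with respect to $N(b,s^2I)$ is $\|a-b\|_2^2/(2s^2)$.

\section{Preparatory lemmas}\label{sec3}

The first four lemmas concern $\M_{d,r}$ and are used for part $(A)$. The last two hold in every normed space and are used for part $(B)$. We begin with the rotation argument. Its important feature is that the bound does not depend on the number $r$ of columns.

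\begin{lemma}\label{lem:rotation}
Let $A\subseteq\M_{d,r}$ be a finite nonempty set of diameter at most $2$, let $S$ be a density matrix, and let $0<\tau\le1$. Then there is $z\in\conv(A)$ such that
\[ \big|\{x\in A\colon \|x-z\|_S\le1+\tau\}\big|\ge\exp\big(-C\tau^{-5}d\big)\,|A|. \]
\end{lemma}

\begin{proof}
Set $\sigma:=\tau/2$ and $\ell:=\lceil16\pi^2/\tau^2\rceil$. Consider the following independent random objects: $\bx$, uniform in $A$; vectors $\bu,\bv,\bu_1,\dots,\bu_\ell$ in $\R^r$ with law $N(0,S)$; and vectors $\bg,\bg_1,\dots,\bg_\ell$ in $\R^d$ with law $N(0,d^{-1}I)$. For $0\le j\le\ell$ put
\[ \bO_j:=(\bu_i,\ \bx\bu_i+\sigma\bg_i)_{1\le i\le j} \qquad\text{and}\qquad \bz_j:=\E[\bx\,|\,\bO_j]\in\conv(A). \]

\emph{Step 1: a time at which the mean is stable.} The sequence $(\bz_j)$ is a martingale and $\|\cdot\|_S$ is Hilbertian, so $\sum_{j<\ell}\E\|\bz_{j+1}-\bz_j\|_S^2=\E\|\bz_\ell-\bz_0\|_S^2\le4$. Fix a deterministic $j<\ell$ with
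\begin{equation}\label{eq:stable}
\E\|\bz_{j+1}-\bz_j\|_S^2\le\frac4\ell\le\Big(\frac\tau{2\pi}\Big)^2.
\end{equation}

\emph{Step 2: rotation.} For $\theta\in[0,\pi]$ define
\[ \bu^\theta:=\bu\cos\theta+\bv\sin\theta,\qquad \bv^\theta:=-\bu\sin\theta+\bv\cos\theta,\qquad \bW^\theta:=(\bx-\bz_j)\bu^\theta+\sigma\bg. \]
For each $\theta$, the pair $(\bu^\theta,\bv^\theta)$ has the same law as $(\bu,\bv)$ and generates the same $\sigma$-algebra. Let
\[ \Phi(w):=\max_{y\in A}\big\|w-(y-\bz_j)\bu\big\|_2^2\quad(w\in\R^d), \qquad F(\theta):=\E\,\Phi(\bW^\theta). \]
The random function $\Phi$ is determined by $(\bO_j,\bu)$ and does not depend on $\theta$. Choosing $y=\bx$ in the maximum, and using that $\bg$ is centered and independent of the other variables, we see that $F(\theta)\ge\sigma^2>0$ for all $\theta$. The same choice, together with \eqref{eq:Snorm}, gives
\begin{equation}\label{eq:Fpi}
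F(\pi)\ge\E\big\|-2(\bx-\bz_j)\bu+\sigma\bg\big\|_2^2\ge4\,\E\|\bx-\bz_j\|_S^2.
\end{equation}
Since $A$ has diameter at most $2$ in the operator norm,
\[ \Phi(\bW^0)^{1/2}=\max_{y\in A}\|(\bx-y)\bu+\sigma\bg\|_2\le2\|\bu\|_2+\sigma\|\bg\|_2, \]
and therefore
\begin{equation}\label{eq:F0}
F(0)^{1/2}\le2+\sigma.
\end{equation}

We now bound $F'$. The function $\Phi$ is convex, and $\|\nabla\Phi\|_2=2\Phi^{1/2}$ almost everywhere. Averaging over $\bg$ alone, the map $a\mapsto\E_\bg\Phi(a+\sigma\bg)$ is smooth. Its gradient is $\E_\bg\nabla\Phi(a+\sigma\bg)$, which has norm at most $2(\|a\|_2+\sigma+2\|\bu\|_2)$. Hence, by dominated convergence, $F$ is continuously differentiable and
\[ F'(\theta)=\E\big\langle\nabla\Phi(\bW^\theta),\,(\bx-\bz_j)\bv^\theta\big\rangle. \]
Fix $\theta$, and let $\mathcal G$ be the $\sigma$-algebra generated by $\bO_j$, $\bu^\theta$, $\bv^\theta$ and $\bx\bu^\theta+\sigma\bg$. Then $\nabla\Phi(\bW^\theta)$, $\bz_j$ and $\bv^\theta$ are $\mathcal G$-measurable. Since $\bv^\theta$ is independent of $(\bx,\bO_j,\bu^\theta,\bg)$, we have
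\[ \bz':=\E[\bx\,|\,\mathcal G]=\E\big[\bx\,\big|\,\bO_j,\ \bu^\theta,\ \bx\bu^\theta+\sigma\bg\big]. \]
Thus $(\bz_j,\bz')$ has the same law as $(\bz_j,\bz_{j+1})$ and is independent of $\bv^\theta$. Conditioning on $\mathcal G$ and then applying the Cauchy--Schwarz inequality, \eqref{eq:Snorm} and \eqref{eq:stable}, we get
\[ F'(\theta)=\E\big\langle\nabla\Phi(\bW^\theta),\,(\bz'-\bz_j)\bv^\theta\big\rangle
\le2F(\theta)^{1/2}\big(\E\|\bz'-\bz_j\|_S^2\big)^{1/2}\le 2F(\theta)^{1/2}\cdot\frac\tau{2\pi}. \]
It follows that $F(\pi)^{1/2}\le F(0)^{1/2}+\tau/2$. By \eqref{eq:Fpi} and \eqref{eq:F0},
\[ \big(\E\|\bx-\bz_j\|_S^2\big)^{1/2}\le1+\frac\tau2, \]
and so Markov's inequality gives
\begin{equation}\label{eq:markov}
\PP\big(\|\bx-\bz_j\|_S\le1+\tau\big)\ge1-\frac{1+\tau/2}{1+\tau}\ge\frac\tau4.
\end{equation}

\emph{Step 3: the information in the observations.} Let $p$ be the maximum over $z\in\conv(A)$ of the proportion of points $x\in A$ with $\|x-z\|_S\le1+\tau$. Write $\bz_j=\zeta(\bO_j)$ for a Borel map $\zeta$ with values in $\conv(A)$, and let $E:=\{(x,o)\colon\|x-\zeta(o)\|_S\le1+\tau\}$. Fix $x_0\in A$. Let $\mathsf P$ be the law of $(\bx,\bO_j)$, and let $\mathsf Q$ be the law of $\big(\bx,(\bu_i,\,x_0\bu_i+\sigma\bg_i)_{1\le i\le j}\big)$.

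Under $\mathsf Q$ the two components are independent, so $\mathsf Q(E)\le p$. By \eqref{eq:markov}, $\mathsf P(E)\ge\tau/4$. Conditionally on $\bx,\bu_1,\dots,\bu_j$, both laws are Gaussian with covariance $(\sigma^2/d)I$. The chain rule for relative entropy therefore gives
\[ \mathrm{KL}(\mathsf P\|\mathsf Q)=\frac d{2\sigma^2}\sum_{i=1}^j\E\|(\bx-x_0)\bu_i\|_2^2\le\frac{8\ell d}{\tau^2}. \]
By Fact~\ref{fact:KL}, $\log(1/p)\le\frac4\tau\big(8\ell d\tau^{-2}+\log2\big)\le C\tau^{-5}d$.
\end{proof}

Next we replace the seminorm $\|\cdot\|_S$ by the operator norm.

\begin{lemma}\label{lem:jung}
Let $A\subseteq\M_{d,r}$ be a finite nonempty set of diameter at most $2$, and let $0<\tau\le1$. Then there is $z\in\M_{d,r}$ such that
\[ \big|\{x\in A\colon\|x-z\|_\op\le1+\tau\}\big|\ge\exp\big(-C\tau^{-7}(d+r^2)\log(2r)\big)\,|A|. \]
\end{lemma}

\begin{proof}
It suffices to obtain the radius $1+3\tau$. Set $\beta:=\tau/4$ and $T:=\lceil4\tau^{-2}\log(2r)\rceil$. Starting from $A_0:=A$ and the $r\times r$ matrix $H_0:=0$, we do the following for $j=1,\dots,T$.

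Apply Lemma~\ref{lem:rotation} to $A_{j-1}$ and the density matrix $S_j:=e^{\beta H_{j-1}}/\tr e^{\beta H_{j-1}}$, and call the resulting center $z_j\in\conv(A)$. For $x\in A$, the matrix $M_j(x):=(x-z_j)^*(x-z_j)$ is positive semidefinite and has norm at most $4$. By Fact~\ref{fact:cells}, the ball of radius $4$ in $\M_{r,r}$ splits into at most $(20/\tau)^{r^2}$ cells of diameter at most $\tau$. Among the points $x\in A_{j-1}$ with $\|x-z_j\|_{S_j}\le1+\tau$, keep those for which $M_j(x)$ lies in the most popular cell, and let $A_j$ be the set of points kept. Let $Q_j:=M_j(x_j)$ for some $x_j\in A_j$, and put $H_j:=H_{j-1}+Q_j$. Then
\begin{equation}\label{eq:Qj}
\tr(S_jQ_j)\le(1+\tau)^2 \qquad\text{and}\qquad \|M_j(x)-Q_j\|_\op\le\tau\ \text{ for all }x\in A_j.
\end{equation}
Moreover, $|A_j|\ge\exp\big(-C\tau^{-5}(d+r^2)\big)|A_{j-1}|$. So $A_T$ has the cardinality required in the statement, and it remains to place it in a ball.

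The eigenvalues of $\beta Q_j$ lie in $[0,\tau]$, and $e^s\le1+(1+\tau)s$ on this interval. By the Golden--Thompson inequality and \eqref{eq:Qj},
\[ \frac{\tr e^{\beta H_j}}{\tr e^{\beta H_{j-1}}}\le\tr\big(S_je^{\beta Q_j}\big)\le1+\beta(1+\tau)^3. \]
Multiplying these inequalities yields $\beta\|H_T\|_\op\le\log r+T\beta(1+\tau)^3$. By the choice of $T$, we have $\|H_T\|_\op/T\le(1+\tau)^3+\tau$. Let $z:=\frac1T\sum_{j=1}^Tz_j$. For $x\in A_T$ and a unit vector $u\in\R^r$, convexity and \eqref{eq:Qj} give
\[ \|(x-z)u\|_2^2\le\frac1T\sum_{j=1}^T\langle M_j(x)u,u\rangle\le\frac{\|H_T\|_\op}T+\tau\le(1+\tau)^3+2\tau\le(1+3\tau)^2. \qedhere \]
\end{proof}

In Hilbert space, a set in the unit ball whose separation exceeds $\sqrt2$ by a fixed amount has bounded size. The next lemma is a version of this for matrices. This time the bound does not depend on the number $d$ of rows.

\begin{lemma}\label{lem:packing}
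Let $0<\tau\le1$, and let $A$ be a finite nonempty subset of the unit ball of $\M_{d,r}$ such that $\|x-y\|_\op^2\ge2+\tau$ for all distinct $x,y\in A$. Then $\log|A|\le C\tau^{-2}r^2\log(2r/\tau)$.
\end{lemma}

\begin{proof}
Set
\[ b:=\frac\tau8,\qquad J:=\Big\lfloor\frac r{b^2}\Big\rfloor+1,\qquad\kappa:=\sqrt{\frac\tau{2J}},\qquad q:=\Big(\frac5\kappa\Big)^r, \]
and note that $\kappa\le b$. Partition the Euclidean unit ball of $\R^r$ into at most $q$ cells of diameter at most $\kappa$. It is enough to prove that $|A|<(2q^2)^J$, so assume the opposite.

We construct sets $A=A_0\supseteq A_1\supseteq\dots\supseteq A_J$ with $|A_j|\ge(2q^2)^{J-j}$, and orthonormal vectors $\varphi_1,\dots,\varphi_J\in\R^d$, such that
\begin{equation}\label{eq:invariant}
\|x^*\varphi_i\|_2\ge b\quad\text{and}\quad\|(x-y)^*\varphi_i\|_2\le\kappa\qquad\text{for all } 1\le i\le j \text{ and } x,y\in A_j.
\end{equation}
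Suppose that this has been done up to some $j<J$. Fix $y\in A_j$, and let $P$ be the orthogonal projection onto $\{\varphi_1,\dots,\varphi_j\}^\perp$. For each $x\in A_j\setminus\{y\}$ choose a unit vector $u_x$ with $\|(x-y)u_x\|_2^2\ge2+\tau$. By \eqref{eq:invariant},
\[ \|Pxu_x-Pyu_x\|_2^2\ge2+\tau-J\kappa^2=2+\frac\tau2. \]
Both $Pxu_x$ and $Pyu_x$ have length at most $1$, so $\langle xu_x,Pyu_x\rangle\le-\tau/4$. Hence $\|x^*Pyu_x\|_2\ge2b$.

Keep the points $x\in A_j\setminus\{y\}$ for which $u_x$ lies in the most popular cell, and let $u$ be one of the corresponding vectors $u_x$. Every point kept satisfies $\|x^*Pyu\|_2\ge2b-\kappa\ge b$. In particular $Pyu\ne0$. The unit vector $\varphi_{j+1}:=Pyu/\|Pyu\|_2$ is orthogonal to $\varphi_1,\dots,\varphi_j$, and since $\|Pyu\|_2\le1$, every point kept satisfies $\|x^*\varphi_{j+1}\|_2\ge b$. Among these points, let $A_{j+1}$ consist of those for which $x^*\varphi_{j+1}$ lies in the most popular cell. Then \eqref{eq:invariant} holds for $j+1$, and $|A_{j+1}|\ge(|A_j|-1)/q^2\ge|A_j|/(2q^2)$. This completes the construction.

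The set $A_J$ is nonempty, and any $x\in A_J$ satisfies
\[ r\ge\tr(xx^*)\ge\sum_{i=1}^J\|x^*\varphi_i\|_2^2\ge Jb^2>r, \]
a contradiction.
\end{proof}

The following lemma shrinks a ball slightly. It is needed only for the endpoint $D=\sqrt2$.

\begin{lemma}\label{lem:shrink}
Let $0<t\le\frac14$, and assume that $r\le10^{-4}\,td$. For every finite subset $A$ of the unit ball of $\M_{d,r}$ there is $z\in\M_{d,r}$ such that
\[ \big|\{x\in A\colon\|x-z\|_\op^2\le1-t/2\}\big|\ge\tfrac12\,e^{-tdr/2}\,|A|. \]
\end{lemma}

\begin{proof}
Let $\bG$ be a $d\times r$ standard Gaussian matrix, and let $\bZ:=\sqrt{t/d}\,\bG$. Fix $x\in A$ and consider the symmetric set
\[ E:=\big\{w\in\M_{d,r}\colon\|w\|_\op\le1.03\sqrt t\ \text{ and }\ \|x^*w\|_\op\le0.04\,t\big\}. \]
Let $V$ be a $d\times r$ matrix with orthonormal columns whose range contains that of $x$. Then $\|x^*\bG\|_\op\le\|V^*\bG\|_\op$, and $V^*\bG$ is an $r\times r$ standard Gaussian matrix. By Fact~\ref{fact:gauss}(iv), with probability at least $1-2e^{-2}>\frac12$ we have both $\|\bG\|_\op\le\sqrt d+3\sqrt r$ and $\|x^*\bG\|_\op\le4\sqrt r$. As $\sqrt{r/d}\le0.01\sqrt t$, this shows that $\PP(\bZ\in E)\ge\frac12$.

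Since $\tr(x^*x)\le r$, Fact~\ref{fact:gauss}(iii) with $a=\sqrt{td}\,x$ gives $\PP(\bZ-tx\in E)\ge\frac12e^{-tdr/2}$. When $w:=\bZ-tx$ belongs to $E$,
\[ \|x-\bZ\|_\op^2=\|(1-t)x-w\|_\op^2\le(1-t)^2+0.08\,t+1.07\,t\le1-\frac t2. \]
Summing these probabilities over $x\in A$, we find a suitable value of $\bZ$.
\end{proof}

We turn to general normed spaces. In \cite{ADTT25}, the small-ball probabilities of a sum of independent vectors from $B_X$ are bounded from above. The next lemma bounds them from below in terms of $e_D(X)$.

\begin{lemma}\label{lem:smallball}
Let $X=(\R^n,\|\cdot\|_X)$, let $D>1$, and set $N:=e_D(X)$. Let $\bY_1,\bY_2,\dots$ be i.i.d.\ symmetric random vectors with values in $B_X$. Then for every integer $j\ge0$, with $k:=2^j$,
\[ \PP\Bigg(\Big\|\sum_{i=1}^k\bY_i\Big\|_X\le kD^{-j}\Bigg)\ge N^{-2(k-1)}. \]
\end{lemma}

\begin{proof}
Denote the probability by $p_j$, so that $p_0=1$. Assume that the bound holds for $j$. Let $R:=(2/D)^j$, and let $\nu$ be the law of $\sum_{i=1}^k\bY_i$ conditioned on the ball $RB_X$. Among any $N+1$ points of this ball, two are at distance less than $2R/D$, for otherwise they would form a $D$-equilateral set. By the union bound, two independent samples from $\nu$ are at distance less than $2R/D$ with probability at least $\binom{N+1}2^{-1}\ge N^{-2}$. By symmetry, $\sum_{i=1}^{2k}\bY_i$ is distributed as the difference of two independent copies of $\sum_{i=1}^k\bY_i$. Hence $p_{j+1}\ge p_j^2N^{-2}\ge N^{-2(2k-1)}$.
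\end{proof}

\begin{lemma}\label{lem:cancel}
For $D>1$ and $0<\eta<1$ there is $C(D,\eta)>0$ such that the following holds. If $X=(\R^n,\|\cdot\|_X)$, $w\ge C(D,\eta)\log e_D(X)$ is an integer, $f_1,\dots,f_w\in B_X^\circ$, and $\bxi$ is uniform in $\{-1,1\}^w$, then
\[ \E\Big\|\sum_{i=1}^w\bxi_if_i\Big\|_{X^*}\le\eta w. \]
\end{lemma}

\begin{proof}
Write $h(\xi):=\|\sum_i\xi_if_i\|_{X^*}$, and suppose that $\E h(\bxi)>\eta w$. We show that $w$ is then less than a constant multiple of $\log e_D(X)$. Choose a map $y\colon\{-1,1\}^w\to B_X$ with
\[ y(-\xi)=-y(\xi)\qquad\text{and}\qquad\sum_{i=1}^w\xi_i\langle f_i,y(\xi)\rangle=h(\xi). \]
Let $j$ be the least integer with $D^{-j}\le\eta/4$, and set $k:=2^j$ and $p:=2^{1-k}$. Take independent copies $\bxi^1,\dots,\bxi^k$ of $\bxi$. The vectors $\bY_a:=y(\bxi^a)$, $1\le a\le k$, are i.i.d.\ and symmetric. Put
\[ I:=\{i\colon\bxi_i^1=\dots=\bxi_i^k\}\qquad\text{and}\qquad\Sigma_a:=\sum_{i\in I}\Big(\bxi_i^a\langle f_i,\bY_a\rangle-\frac\eta4\Big). \]

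Fix $a$. By Fact~\ref{fact:mcdiarmid}, $\PP\big(h(\bxi^a)\le\eta w/2\big)\le\exp(-\eta^2w/8)$. Now condition on a value of $\bxi^a$ with $h(\bxi^a)>\eta w/2$. The events $\{i\in I\}$ are then independent, each of probability $p$. So $\Sigma_a$ is a linear combination of $w$ independent indicators with coefficients of modulus at most $2$, and its mean is at least $p\eta w/4$. A second application of Fact~\ref{fact:mcdiarmid} gives, after removing the conditioning,
\[ \PP(\Sigma_a\le0)\le2\exp\big(-p^2\eta^2w/32\big). \]

If $\Sigma_1,\dots,\Sigma_k$ are all positive, then $I\ne\emptyset$, and the functional $f:=|I|^{-1}\sum_{i\in I}\bxi_i^1f_i\in B_X^\circ$ satisfies $\langle f,\bY_a\rangle>\eta/4$ for every $a$. In that case $\|\sum_a\bY_a\|_X>k\eta/4\ge kD^{-j}$. Comparing with Lemma~\ref{lem:smallball}, we obtain
\[ e_D(X)^{-2k}\le\PP\Bigg(\Big\|\sum_{a=1}^k\bY_a\Big\|_X\le kD^{-j}\Bigg)\le2k\exp\big(-p^2\eta^2w/32\big). \]
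Since $e_D(X)\ge2$, and $k$ and $p$ depend only on $D$ and $\eta$, this gives $w<C(D,\eta)\log e_D(X)$ for a suitable constant.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec4}

\subsection{Proof of part $(A)$}

Set $r:=\lceil n^{1/3}\rceil$ and $d:=r^2$, and let $X_n$ be an $n$-dimensional subspace of $\M_{d,r}$. Let $A\subseteq X_n$ be $D$-equilateral. After scaling, its nonzero distances lie in $[2/D,2]$. We work in the ambient space $\M_{d,r}$.

\subsubsection*{Case 1: $D<\sqrt2$}

Choose $\tau=\tau(D)\in(0,1]$ with $D^2(1+\tau)^2(2+\tau)\le4$. By Lemma~\ref{lem:jung}, some ball of radius $1+\tau$ contains a set $A'\subseteq A$ with
\[ \log|A|\le\log|A'|+C\tau^{-7}r^2\log(2r). \]
Translate this ball to the origin and divide by $1+\tau$. The image of $A'$ lies in the unit ball, and its nonzero squared distances are at least $4D^{-2}(1+\tau)^{-2}\ge2+\tau$. Lemma~\ref{lem:packing} gives $\log|A'|\le C\tau^{-2}r^2\log(2r/\tau)$. Hence $\log|A|\le\alpha_1(D)\,n^{2/3}\log n$.

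\subsubsection*{Case 2: $D=\sqrt2$}

Set $\tau:=n^{-1/24}$ and $t:=8\tau$. In view of \eqref{eq:trivial}, we may assume that $n$ exceeds any given absolute constant. Then $t\le\frac14$ and $r/d\le n^{-1/3}\le10^{-4}t$. Apply Lemma~\ref{lem:jung}, and then apply Lemma~\ref{lem:shrink} to the resulting subset after translating and rescaling it. This produces a set $A''\subseteq A$ with
\[ \log|A|\le\log|A''|+C\tau^{-7}r^2\log(2r)+4\tau r^3+\log2, \]
which lies in a ball of radius $\rho$, where
\[ \rho^2=(1+\tau)^2(1-4\tau)\le(1+3\tau)(1-4\tau)\le1-\tau. \]
After division by $\rho$, the nonzero squared distances in $A''$ are at least $2/(1-\tau)\ge2+\tau$. By Lemma~\ref{lem:packing}, $\log|A''|\le C\tau^{-2}r^2\log(2r/\tau)$. Altogether,
\[ \log|A|\le C\big(\tau^{-7}n^{2/3}\log n+\tau n\big)\le\alpha_2\,n^{23/24}\log n. \]
This proves part $(A)$.

\subsection{Construction of the random points for part $(B)$}

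We may assume that $X=(\R^n,\|\cdot\|_X)$ is in isotropic position. Let $N:=e_D(X)\ge2$ and $\Lambda:=\max\{1,\E\|\bG\|_X\}$, where $\bG$ is a standard Gaussian vector in $\R^n$. With $c_0$ as in Theorem~\ref{thm:BM}, set
\begin{equation}\label{eq:parameters}
c_1:=\frac{c_0}{8e^2},\qquad\eta:=\frac{c_1}{10}\Big(1-\frac1D\Big),\qquad\delta:=\frac\eta{\sqrt{8\log(N+1)}},\qquad w:=\big\lceil C(D,\eta)\log N\big\rceil,
\end{equation}
where $C(D,\eta)$ comes from Lemma~\ref{lem:cancel}.

Let $\mathcal N_0$ be a maximal subset of $B_X^\circ$ that is $\delta$-separated in the Euclidean norm, and let $\mathcal N:=\mathcal N_0\cup(-\mathcal N_0)$. Every $f\in B_X^\circ$ has an approximant $\widehat f\in\mathcal N$ with $\|f-\widehat f\|_2\le\delta$. By Fact~\ref{fact:gauss}(i), $\log|\mathcal N|\le\log2+C\Lambda^2/\delta^2$, and so
\[ w\log|\mathcal N|\le C(D)\,\Lambda^2\log^2N. \]
If $w\log|\mathcal N|>n$, it follows that
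\begin{equation}\label{eq:goal}
\log N\ge c(D)\,\frac{\sqrt n}\Lambda,
\end{equation}
which gives part $(B)$ by Theorem~\ref{thm:M}. We therefore assume that
\begin{equation}\label{eq:assumption}
|\mathcal N|^w\le e^n,
\end{equation}
and we derive a contradiction by finding a $D$-equilateral set with $N+1$ points.

Define the origin-symmetric convex bodies
\[ K:=\big\{x\in B_X\colon\|x\|_2^2\le2n\big\},\qquad L:=\big\{x\in K\colon|\langle f,x\rangle|\le2\eta\ \text{ for all }f\in\mathcal N\big\}. \]
By isotropy and Markov's inequality, $\vol(K)\ge\frac12\vol(B_X)$. Our points are independent random vectors $\bZ_1,\dots,\bZ_{N+1}$, each with the law of $\bG$ conditioned on $L$.

\subsection{A small-ball estimate}

\begin{claim}\label{cl:volume}
We have $\vol(L)\ge\big(\frac{c_0}{4e}\big)^n\vol(B_X)$.
\end{claim}

\begin{proof}
Let $f\in\conv(\mathcal N)$, and let $\mathbf f_1,\dots,\mathbf f_w$ be i.i.d.\ random elements of $\mathcal N$ with mean $f$. Let $\bxi$ be an independent uniform sign vector. By symmetrization and Lemma~\ref{lem:cancel},
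\[ \E\Big\|f-\frac1w\sum_{i=1}^w\mathbf f_i\Big\|_{X^*}\le\frac2w\,\E\Big\|\sum_{i=1}^w\bxi_i\mathbf f_i\Big\|_{X^*}\le2\eta. \]
Thus $\conv(\mathcal N)$ is covered by at most $|\mathcal N|^w$ translates of $2\eta B_X^\circ$. Now
\[ L^\circ=\conv\big(K^\circ\cup(2\eta)^{-1}\mathcal N\big)\subseteq K^\circ+(2\eta)^{-1}\conv(\mathcal N), \]
and $B_X^\circ\subseteq K^\circ$. So $L^\circ$ is covered by at most $|\mathcal N|^w$ translates of $2K^\circ$. By \eqref{eq:assumption}, $\vol(L^\circ)\le(2e)^n\vol(K^\circ)$. Theorem~\ref{thm:BM} then gives $\vol(L)\ge\big(\frac{c_0}{2e}\big)^n\vol(K)$, and the claim follows.
\end{proof}

On $L$ we have $e^{-n}\le e^{-\|x\|_2^2/2}\le1$, so the density of $\bZ_1$ is at most $e^n/\vol(L)$. Conditioning on $\bZ_2$, and using Claim~\ref{cl:volume} and \eqref{eq:parameters}, we obtain
\begin{equation}\label{eq:notsmall}
\PP\big(\|\bZ_1-\bZ_2\|_X\le c_1\big)\le\frac{e^nc_1^n\vol(B_X)}{\vol(L)}\le2^{-n}\le\frac14.
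\end{equation}

\subsection{Completion of the proof of part $(B)$}

Define
\[ \psi(x):=\sup_{f\in B_X^\circ}\langle f-\widehat f,x\rangle\qquad(x\in\R^n). \]
This function is $\delta$-Lipschitz with respect to the Euclidean norm. If $x,x'\in L$, then $|\langle\widehat f,x-x'\rangle|\le4\eta$ for every $f\in B_X^\circ$, and hence
\[ \big|\psi(x-x')-\|x-x'\|_X\big|\le4\eta. \]
The pair $(\bZ_1,\bZ_2)$ is a standard Gaussian vector in $\R^{2n}$ conditioned on the convex body $L\times L$, and the map $(x,x')\mapsto\psi(x-x')$ is $\sqrt2\,\delta$-Lipschitz. Let $a:=\E\,\psi(\bZ_1-\bZ_2)$. By Fact~\ref{fact:gauss}(ii) and the choice of $\delta$,
\begin{equation}\label{eq:concentration}
\PP\Big(\big|\,\|\bZ_1-\bZ_2\|_X-a\,\big|>5\eta\Big)\le2\exp\Big(-\frac{\eta^2}{4\delta^2}\Big)=\frac2{(N+1)^2}.
\end{equation}

The probabilities in \eqref{eq:notsmall} and \eqref{eq:concentration} add up to at most $\frac14+\frac29<1$. Some outcome avoids both events, so $a+5\eta>c_1$. By the choice of $\eta$,
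\[ a-5\eta\ge(a+5\eta)\Big(1-\frac{10\eta}{c_1}\Big)=\frac{a+5\eta}D>0. \]
Finally, $\binom{N+1}2\cdot\frac2{(N+1)^2}<1$. By \eqref{eq:concentration} and the union bound, with positive probability all the distances $\|\bZ_i-\bZ_j\|_X$ with $i\ne j$ lie in $[a-5\eta,a+5\eta]$. The points $\bZ_1,\dots,\bZ_{N+1}$ are then distinct and form a $D$-equilateral set, contrary to the definition of $N$. Hence \eqref{eq:assumption} fails, \eqref{eq:goal} holds, and Theorem~\ref{thm:main} is proved. \qed

\begin{remark}\label{rem:position}
Up to the value of $c_1$, the proof of part $(B)$ needs only a position in which $\vol(K)\ge c^n\vol(B_X)$ and $\Lambda\le C\log n$. The classical $\ell$-position, scaled so that $\E\|\bG\|_{X^*}=n$, has both properties, by Sudakov's inequality and the $MM^*$ estimate \cite{Pi89}. The advantage of the isotropic position is that recent preprints give $\Lambda\le C\sqrt{\log n}$ there, by combining \cite{BK25} with a third-moment bound of Letwin (see \cite{Bi26,GMP26}). With that estimate, \eqref{eq:goal} improves part $(B)$ to $\log e_D(X)\ge c(D)\sqrt{n/\log n}$.
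\end{remark}

\end{document}
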